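\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
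\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ho}{\widehat{\cO}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\OB}{\cO\mathbb{B}_{\dR}}
\newcommand{\OC}{\cO\C}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{Hodge-Tate Norms on Shimura Varieties and the Andr\'e-Oort Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and main results}

We give a short proof of the Andr\'e-Oort conjecture, which is the following theorem of Pila, Shankar and Tsimerman \cite{PST}:

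\begin{theorem}\label{ao}
A subvariety of a Shimura variety contains only finitely many maximal special subvarieties.
\end{theorem}

Andr\'e \cite{And} treated a product of two modular curves, and Klingler, Ullmo and Yafaev \cite{KY,UY} treated the general case under GRH. The unconditional proofs follow the point-counting strategy of Pila and Zannier \cite{PZ,Pil}, which needs a lower bound for Galois orbits of special points. Tsimerman \cite{Tsi} deduced this bound for $\cA_g$ from the averaged Colmez formula \cite{AGHM,YZ}. Binyamini, Schmidt and Yafaev \cite{BSY} then showed that in general it follows from an upper bound for heights. That upper bound is the central result of \cite{PST}, and it is what we reprove:

\begin{theorem}\label{height}
Let $S_K(G,X)$ be a Shimura variety with $G$ adjoint, and let $h$ be a Weil height for an ample line bundle on a projective compactification. For each $\varepsilon>0$ there is a constant $C$ with the following property. Let $(T,r)\subset(G,X)$ be a $0$-dimensional Shimura datum, let $E_T$ be the splitting field of $T$, and let $M$ be the index of $K\cap T(\A_f)$ in the maximal compact subgroup $K_T$ of $T(\A_f)$. Then every $x$ in the image of $S_{K\cap T(\A_f)}(T,r)$ satisfies
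$$h(x)\le C\,(M\,|\disc E_T|)^{\varepsilon}.$$
\end{theorem}

We know of two earlier proofs: the original one, and a recent one of Guo and Zhao \cite{GZ}, who also report and repair three gaps in \cite{PST}. Both rest on integral $p$-adic Hodge theory over the Shimura variety. They use rigidity and Higgs-de Rham flows, following Esnault and Groechenig, to show that the automorphic local systems are crystalline at almost all primes. They show that special points are integral at those primes. They then construct crystalline lattices, by relative Fontaine-Laffaille theory in \cite{PST} and by prismatic $F$-crystals in \cite{GZ}, and identify them with the lattices of a fixed integral model.

The present proof has none of these steps. Their place is taken by the maximum principle and a lemma of Ax on valued fields.

\subsection{Method of proof}

Let $\lambda$ be the dual of the canonical bundle of the Shimura variety. At a place above $p$ it carries two norms. The \emph{model norm} comes from a fixed integral model, and computes Weil heights. The \emph{Hodge-Tate norm} comes from the lattice in the $p$-adic local system, and is functorial. At a special point, functoriality expresses the Hodge-Tate norm in terms of CM abelian varieties. So the problem is to compare the two norms, uniformly in the point and in $p$. This much is the strategy of \cite{PST}.

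We show directly that the two norms differ by a factor $p^{O(1/p)}$ at every algebraic point (Theorem \ref{compare}). This looks too weak, because $\sum\log p/p$ diverges. However, the quantity that we finally have to estimate at $p$ is a ratio of model norms, all defined over one number field $k$. It is therefore a power of $p$ whose exponent has denominator at most $[k:\Q]$. An exponent of this kind which is $O(1/p)$ vanishes once $p$ is large compared with $[k:\Q]$. The total error is then $O(\log[k:\Q])$, which is harmless.

\subsection{Bounding the Hodge-Tate norm}

The Hodge-Tate norm of a local generator of $\lambda$ is the norm of a vector of functions on a perfectoid cover. The maximum principle bounds it from above by its value at the Gauss point. To bound it from below we need a dual vector of controlled size, and this is supplied by a bound for the Sen operator $\Theta$.

The operator $\Theta$ depends on a choice of local coordinates, but Ax's lemma shows that changing them moves it by at most $p^{O(1/p)}$. If $\Theta$ were larger than this, its leading term would be independent of all choices. The coordinates of that leading term would be integral over every affine open of a proper variety over $\Fbar_p$, and hence constant. So $\Theta$ would be large everywhere. But at one fixed special point $\Theta$ is, up to sign, the derivative of the Hodge cocharacter, which is integral for almost all $p$.

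\subsection{What is quoted and what is new}

Apart from standard facts, we quote five results which are also inputs to both earlier proofs. These are the reduction in \cite{BSY}, the bound for Faltings heights in \cite{Tsi}, the estimate of Daw and Orr \cite{DO}, Milne's canonical models of automorphic vector bundles \cite{Mil}, and the de Rham comparison theorem of Diao, Lan, Liu and Zhu \cite{DLLZ2}. The last of these is a statement with $\Q_p$-coefficients, for one prime at a time, and gives no uniformity in $p$. We also quote Ax's lemma \cite{Ax} and an estimate of Fargues for a single abelian variety \cite{FGL}. Each is stated where it is used. No result of \cite{PST} or \cite{GZ} is used.

Several ideas are borrowed. The Hodge-Tate norm is the intrinsic norm of \cite[\S4]{PST}, where an error of the shape $p^{O(1/p)}$ already occurs in the comparison with the crystalline norm. Normalizing at one special point is done in \cite[\S9]{PST} and in \cite{GZ}. Expressing the height through the full CM types of a single field is due to Zhao and Guo-Zhao (see \cite{Zha} and \cite[\S1]{GZ}), in the spirit of Colmez \cite{Col}. Our Proposition \ref{relation} is a version of their identity for characters, and Theorem \ref{main} also follows from \cite[Theorems 1.2, 1.3]{GZ}. For Sen operators in families see \cite{Shi,Pan,RC}. The trace argument in \S\ref{S-ax} goes back to Tate \cite{Tat} and Faltings \cite{Fal}, and approximating Hodge-Tate periods at finite level is a device of Scholze \cite{Sch2}. What is new, as far as we know, is Theorem \ref{local}(2), which assumes no crystallinity, and the observation that such an inexact comparison suffices. We do not recover the crystallinity theorems of \cite{PST,GZ} or the exact height formula of \cite{GZ}.

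\subsection{Organization of the paper}

The first half of the paper concerns one prime and involves no Shimura varieties. In \S\ref{S-hodge} we write the Hodge-Tate comparison in coordinates, and in \S\ref{S-local} we prove the local estimate. The second half is global. In \S\ref{S-SV} we set up the norms and attach CM abelian varieties to a special point. In \S\ref{S-norms} we compare the norms, and in \S\ref{S-heights} we prove Theorems \ref{height} and \ref{ao}.

\section{$p$-adic Hodge Theory}\label{S-hodge}

\subsection{Notation}

\begin{itemize}
\item The absolute value on $\C_p$ has $|p|=1/p$, and $\rho:=p^{1/(p-1)}$. Thus $\log\rho\le2\log p/p$.
\item We fix a compatible system $\zeta$ of primitive $p$-power roots of unity, put $t=\log[\zeta]$, and use it to trivialize Tate twists. If $\xi$ generates the kernel of $\theta:A_{\inf}\to\cO_{\C_p}$, then $|\theta(\xi/t)|=|\zeta_p-1|^{-1}=\rho$.
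\item A finite free $\Z_p$-module, tensored with a valued field, is normed by making a basis orthonormal.
\item $k\subset\C_p$ is finite over $\Q_p$, and $Y/k$ is smooth, projective and geometrically connected of dimension $n\geq1$, with a strict normal crossings divisor $D$.
\item $\ho$ is the completed structure sheaf on the pro-Kummer-\'etale site of $(Y,D)$. We write $\OB$ and $\OC=\gr^0\OB$ for the logarithmic period sheaves of \cite[\S2.2]{DLLZ2}.
\end{itemize}

\subsection{The Hodge-Tate comparison in coordinates}\label{S-setup}

Until the end of \S\ref{S-local} we are given the following data:
\begin{enumerate}
\item a Kummer \'etale $\Z_p$-local system $\bL$ on $Y$, with a Lie bracket on $\bL[1/p]$;
\item a vector bundle $\cV$ on $Y$ with an integrable logarithmic connection, a Griffiths transverse filtration by sub-bundles, and a filtered Lie bracket, such that $\gr\cV=\gr^{-1}\oplus\gr^0\oplus\gr^1$ has everywhere non-degenerate Killing form and $\gr^{\pm1}$ have rank $n$;
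\item an isomorphism $\cV\otimes\OB\cong\bL\otimes\OB$ respecting connections, filtrations and brackets.
\end{enumerate}
We write $q$ for the Killing forms and for the forms they induce on $\bigwedge^n$, and we put $\lambda=\bigwedge^n\gr^{-1}$. Derivations of a semisimple Lie algebra are inner, so there is a unique section $\delta$ of $\gr^0$ such that $\ad\delta$ is multiplication by $j$ on $\gr^j$. Over $Y_{\C_p}$, sending $z\in\Fil^j\cV$ to $t^{-j}z$ gives an isomorphism of Lie algebras
$$\phi:\gr\cV\otimes\OC\longrightarrow\bL\otimes\OC .$$

Let $U\subset Y^{\mathrm{an}}$ be an affinoid on which $\lambda$ has a generator $e$, with an \'etale map $(s_1,\dots,s_n)$ to the closed unit polydisc such that $D\cap U=\{s_1\cdots s_n=0\}$. Let $\wt U\to U_{\C_p}$ be the profinite Galois cover which parametrizes compatible systems of roots of the $s_i$ together with a basis of $\bL$. We call $U$ a \emph{chart} if $\wt U$ is log affinoid perfectoid. We use the following standard facts \cite[\S\S3.1, 5.3, 5.4, 6.1]{DLLZ1}, \cite[\S\S2.3, 2.4]{DLLZ2}:
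\begin{itemize}
\item After a finite extension of $k$, finitely many charts cover $Y$.
\item Each element of $\ho(\wt U)$ is a uniform limit of functions on finite Galois subcovers, and so is bounded.
\item Over $\wt U$ we have $\OB^+=\mathbb{B}_{\dR}^+[[tW_1,\dots,tW_n]]$ and $\OC=\ho[W_1,\dots,W_n]$. Here $W_i=t^{-1}\log(s_i/[s_i^\flat])$, and $s_i^\flat$ is the system of $p$-power roots of $s_i$. The connection is $\mathbb{B}_{\dR}^+$-linear, and $\nabla(tW_i)=d\log s_i$.
\end{itemize}

Let $\nabla_i:\gr^j\to\gr^{j-1}$ be induced by differentiation along $s_i\,\partial/\partial s_i$. Compatibility with the connections says that $\partial\phi(z)/\partial W_i=\phi(\nabla_iz)$ for sections $z$ of $\gr\cV$. Since $\nabla_i$ kills $\gr^{-1}$, the map $\phi$ sends $\gr^{-1}$ into $\bL\otimes\ho$. It follows in turn that
\begin{equation}\label{theta}
\phi(\delta)=\Theta+\sum_{i=1}^nW_i\vartheta_i,\qquad\text{with }\ \Theta\in(\bL\otimes\ho)(\wt U),\quad\vartheta_i=\phi(\nabla_i\delta)\in\phi(\gr^{-1}).
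\end{equation}
Setting $W_1=\dots=W_n=0$ in $\phi$ gives an isomorphism of Lie algebras $\phi_0:\gr\cV\otimes\ho\to\bL\otimes\ho$ over $\wt U$. It agrees with $\phi$ on $\gr^{-1}$ and sends $\delta$ to $\Theta$. Up to sign, $\Theta$ is the Sen operator in the given coordinates.

If $\tilde y$ is a lift to $\wt U$ of a geometric point $y$ of $U\setminus D$, we regard the value at $\tilde y$ of a section of $\bL\otimes\ho$ as an element of $\bL_y$ tensored with the field of $y$. For sections of $\phi(\gr^{-1})$ this value does not depend on the lift.

\begin{definition}
For $y\in(Y\setminus D)(\bar k)$ and $z\in\lambda_y$, the \emph{Hodge-Tate norm} $\|z\|$ is the norm of $\phi(z)\in\bigwedge^n\bL_y\otimes\C_p$.
\end{definition}

Pulling $\phi$ back to $y$ gives the usual Hodge-Tate isomorphism $\phi_y:\gr\cV_y\otimes\C_p\to\bL_y\otimes\C_p$ of the Galois representation $\bL_y$, so $\|z\|=|\phi_y(z)|$.

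\subsection{Changing coordinates}\label{S-good}

We say that we have \emph{good reduction} if $k/\Q_p$ is unramified, $(Y,D)$ extends to a smooth projective $\cO_k$-scheme $\cY$ with a relative strict normal crossings divisor $\cD$, and $\lambda$ is extended to a line bundle on $\cY$. An \emph{integral chart} is then the generic fiber of the completion of an affine open $\Spec R\subset\cY$ meeting the special fiber, on which $e$ generates $\lambda$, the $s_i$ define an \'etale map to $\A^n_{\cO_k}$, and $\cD=\{s_1\cdots s_n=0\}$. It is a chart, because a $p$-completely \'etale algebra over a perfectoid ring is perfectoid. Such affine opens cover the special fiber.

The special fiber is geometrically integral, so its generic point defines the \emph{Gauss point} $\eta$ of $Y_{\C_p}$. This point lies in every integral chart $U$. The supremum norm on $\cO(U_{\C_p})$ is the absolute value at $\eta$, and the unit ball has reduction $R\otimes_{\cO_k}\Fbar_p$. Let $\cK$ be the completed residue field of $\eta$, let $\cC$ be its completed algebraic closure, and let $\cG$ be its absolute Galois group. We regard $\eta$ as a $\cC$-valued point. The group $\cG$ acts on $\bL_\eta\otimes\cC$ by semilinear isometries.

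\begin{lemma}\label{change}
\begin{enumerate}
\item Let $\tilde y,\tilde y'$ be two lifts to $\wt U$ of a geometric point $y$ of $U\setminus D$, so that $s_i^\flat(\tilde y')=\zeta^{a_i}s_i^\flat(\tilde y)$ with $a_i\in\Z_p$. Then $\Theta(\tilde y')=\Theta(\tilde y)+\sum a_i\vartheta_i(y)$.
\item Assume good reduction. Let $U,U'$ be integral charts, and let $\tilde\eta,\tilde\eta'$ be lifts of $\eta$ to $\wt U,\wt U'$. Then $\Theta(\tilde\eta)=\Theta'(\tilde\eta')+\sum b_i\vartheta'_i(\eta)$ with $|b_i|\le\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of \eqref{theta} involves no choices. In (1) the change of lift replaces $W_i$ by $W_i-a_i$, which gives the claim.

In (2) the formula holds with $b_i$ the value of $W_i'$ at $W=0$, and we must bound it. Work over an affine open $\Spec R$ which meets the special fiber, lies in both charts and avoids $\cD$, and pass to the cover on which both systems of roots are chosen. Setting $tW=0$ gives an $\cO_k$-algebra map $j:R\to\mathbb{B}_{\dR}^+/\xi^2$ which lifts $R\to\ho$ and sends $s_i$ to $[s_i^\flat]$. As $R$ is \'etale over $\cO_k[s_1,\dots,s_n]$, there is only one such lift. Since $k$ is unramified, $\A_{\inf}$ is an $\cO_k$-algebra, so \'etaleness also gives such a lift with values in $\A_{\inf}/\xi^2$. Hence $j$ takes values in $\A_{\inf}/\xi^2$. The $s_i'$ are units of $R$, so $j(s_i')/[s_i'^\flat]=1+\xi a_i$ with $a_i\in\A_{\inf}$. Therefore $b_i=\theta(\xi/t)\theta(a_i)$ has absolute value at most $\rho$.
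\end{proof}

\subsection{Abelian varieties}

The only integral comparison theorem that we need is the following.

\begin{theorem}[Fargues]\label{fargues}
Let $\cA$ be an abelian scheme over the integers of a finite extension of $\Q_p$, with generic fiber $A$. Under the Hodge-Tate inclusion $H^1(A,\cO)\otimes\C_p\to H^1_{\mathrm{et}}(A_{\C_p},\Z_p)\otimes\C_p$, the norms defined by $H^1(\cA,\cO)$ and by $H^1_{\mathrm{et}}(A_{\C_p},\Z_p)$ differ by a factor of at most $\rho^2$.
\end{theorem}

Indeed, by \cite[Proposition 4.15]{Sch1} the inclusion is the transpose of the Hodge-Tate map $T_pA\otimes\cO_{\C_p}\to\omega_{\cA^\vee}\otimes\cO_{\C_p}$ of the $p$-divisible group. By \cite[Th\'eor\`eme II.1.1]{FGL} the cokernel of that map is killed by $p^{2/(p-1)}$.

\section{Bounding the Hodge-Tate Norm}\label{S-local}

A projective model of $(Y,\lambda)$ over $\cO_k$ defines a \emph{model norm} $|\cdot|$ on $\lambda$, for which local generators have norm $1$. For $y\in(Y\setminus D)(\bar k)$ put $\beta(y)=\|z\|/|z|$, where $0\ne z\in\lambda_y$. This section proves the following.

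\begin{theorem}\label{local}
\begin{enumerate}
\item For any model, $\log\beta$ is bounded.
\item Assume good reduction, and take the model $\cY$. Assume also that
\begin{itemize}
\item $p>2n$, the lattice $\bL$ is closed under the bracket, and $q$ is unimodular on $\bL$;
\item there is a point $y_0\in(\cY\setminus\cD)(\cO_k)$ with $|\phi_{y_0}(\delta)|\le1$.
\end{itemize}
Then any two values of $\beta$ differ by a factor of at most $\rho^{2n(2^n+1)}$.
\end{enumerate}
\end{theorem}

In \S\ref{S-max} and \S\ref{S-ax} we assume the hypotheses of (2).

\subsection{The maximum principle}\label{S-max}

The next lemma holds for any $\Z_p$-local system in place of $\bL$, and we shall also apply it to $\bigwedge^n\bL$.

\begin{lemma}\label{max}
\begin{enumerate}
\item Let $U$ be an integral chart and $z\in(\bL\otimes\ho)(\wt U)$. For every lift $\tilde y$ of a point of $(U\setminus D)(\bar k)$ we have $|z(\tilde y)|\le\sup|z(\tilde\eta)|$, where $\tilde\eta$ runs over the lifts of $\eta$.
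\item Suppose given $z_U\in(\bL\otimes\ho)(\wt U)$ for every integral chart $U$. Suppose that, as $U$ and $\tilde\eta$ vary, the vectors $z_U(\tilde\eta)\in\bL_\eta\otimes\cC$ all have the same norm $\ell>0$ and are at distance less than $\ell$ from one another. Then every $y\in(U\setminus D)(\bar k)$ has a lift with $|z_U(\tilde y)|=\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate the coordinates of $z$ in the tautological basis, to within $\varepsilon$, by functions $g_j$ on a finite Galois subcover with group $H$. Put
$$P(Z)=\prod_j\prod_{\gamma\in H}(Z-\gamma g_j)=Z^m+a_1Z^{m-1}+\dots+a_m,\qquad a_i\in\cO(U_{\C_p}).$$
The roots of $P$ at a point are the values of the $g_j$ at its lifts. The largest absolute value of a root is $\max|a_i|^{1/i}$, and $|a_i(y)|\le|a_i(\eta)|$. Letting $\varepsilon\to0$ proves (1).

For (2), we may rescale so that $\ell=1$, since $|\cC^\times|=|\C_p^\times|$. The vectors $z_U(\tilde\eta)$ then have a common non-zero reduction $\bar z$ modulo the maximal ideal of $\cO_\cC$. Form the polynomial $P_U$ for $z_U$, with $\varepsilon<1$. Its coefficients have norm at most $1$, so it has a reduction $\bar P_U$, whose coefficients are regular on the corresponding affine open of $\cY_{\Fbar_p}$. The lifts of $\eta$ run through all bases of $\bL_\eta$. Hence the set of roots of $\bar P_U$ in the residue field of $\cC$ is
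$$\{l(\bar z):0\ne l\in\Hom(\bL_\eta,\F_p)\},$$
which does not depend on $U$. Each root is therefore integral over every member of an affine cover of the normal variety $\cY_{\Fbar_p}$. The coefficients of its minimal polynomial over the function field are then regular everywhere, and so are constant by properness. Thus all the roots lie in $\Fbar_p$, and $\bar P_U$ has constant coefficients. It has a non-zero root because $\bar z\neq0$. So $P_U$ has a root of absolute value $1$ at $y$, and together with (1) this proves (2).
\end{proof}

\subsection{An application of Ax's lemma}\label{S-ax}

\begin{lemma}[Ax \cite{Ax}]\label{ax}
Let $\cK'\subset\cC$ be algebraic over $\cK$, let $u\in\cC$, and let $\ell>0$. If $|\gamma u-u|\le\ell$ for all $\gamma\in\cG$ fixing $\cK'$, then $|u-u'|\le\rho^2\ell$ for some $u'\in\cK'$.
\end{lemma}

Ax proves this for $u$ algebraic over a henselian field, with the constant $p^{p/(p-1)^2}\le\rho^2$. For general $u$ one first moves $u$ by at most $\ell$ to make it algebraic.

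\begin{proposition}\label{higgs}
On every integral chart, $|\vartheta_i(\eta)|\le B:=\rho^{2^n}$ for all $i$.
\end{proposition}

\begin{proof}
Fix a lift of $\eta$ and evaluate everything there. The subspace $\fn=\phi_0(\gr^{-1}\otimes\cC)$ of $\bL_\eta\otimes\cC$ has the $\cK$-structure $\fn_\cK=\phi(\gr^{-1}\otimes\cK)$. The vectors of $\fn_\cK$ are fixed by $\cG$, and they include the $\vartheta_i$. Define $\kappa_i:\cG\to\Z_p$ by $\gamma s_i^\flat=\zeta^{\kappa_i(\gamma)}s_i^\flat$. Lemma \ref{change}(1) gives $\gamma\Theta=\Theta+\sum\kappa_i(\gamma)\vartheta_i$.

\medskip\noindent\emph{Step 1: Moving $\Theta$ into $\fn$.}
Let $\fp=\fn^\perp=\phi_0((\gr^{-1}\oplus\gr^0)\otimes\cC)$. For $z\in\fp$ the operator $\ad z$ preserves the flag $\fn\subset\fp\subset\bL_\eta\otimes\cC$, and $\ad\Theta$ acts on the successive quotients by $-1,0,1$. So $q(\Theta,z)$ is a signed sum of eigenvalues of $\ad z$. As $\bL$ is closed under the bracket, this gives $|q(\Theta,z)|\le|z|$.

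The unit ball of any subspace of $\bL_\eta\otimes\cC$ is a direct summand of $\bL_\eta\otimes\cO_\cC$. Since $q$ is unimodular, there is therefore a vector $\Theta_0$ of norm at most $1$ with $q(\Theta_0,\cdot)=q(\Theta,\cdot)$ on $\fp$. Then $u=\Theta-\Theta_0$ lies in $\fp^\perp=\fn$, and
\begin{equation}\label{cocycle}
\Big|\gamma u-u-\sum_i\kappa_i(\gamma)\vartheta_i\Big|=|\Theta_0-\gamma\Theta_0|\le1\qquad(\gamma\in\cG).
\end{equation}

\noindent\emph{Step 2: A nearly orthogonal basis of $\fn_\cK$.}
Put $B_m=\rho^{2^m-2}$, so that $B_1=1$ and $B_{m+1}=\rho^2B_m^2$. We choose independent vectors $v_1,\dots,v_n\in\fn_\cK$ such that, for each $m$,
\begin{equation}\label{orth}
\max_{j\le m}|a_jv_j|\le B_m\Big|\sum_{j\le m}a_jv_j\Big|\qquad(a_j\in\cC).
\end{equation}
Take any $v_1\neq0$. Given $v_1,\dots,v_m$, take $v\in\fn_\cK$ outside their $\cC$-span. Let $z=\sum z_jv_j$ be a point of the span nearest to $v$, which exists by the remark on direct summands, and put $\ell=|v-z|$. As $v$ is fixed by $\cG$, we have $|\gamma z-z|\le\ell$, and so $|\gamma z_j-z_j|\,|v_j|\le B_m\ell$. Lemma \ref{ax} gives $z'\in\sum\cK v_j$ with $|z-z'|\le\rho^2B_m\ell$. Put $v_{m+1}=v-z'$, so that $|v_{m+1}|\le\rho^2B_m\ell$. If $w=av_{m+1}+w'$ with $w'$ in the span, then $|w|\ge|a|\ell$. Hence $|av_{m+1}|$ and $|w'|$ are both at most $\rho^2B_m|w|$, and \eqref{orth} follows for $m+1$.

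\medskip\noindent\emph{Step 3: Taking a trace.}
Let $\cK_\infty$ be generated over $\cK$ by the $p$-power roots of the $s_i$. The $s_i$ are \'etale coordinates, so they reduce to a $p$-basis of the residue field of $\cK$. The monomials $s^a$ with $a\in(\Z[1/p]\cap[0,1))^n$ are therefore an orthonormal $\cK$-basis of $\cK_\infty$. It follows that $(\kappa_i):\cG\to\Z_p^n$ is surjective, and that taking the coefficient of $1$ is a $\cG$-invariant $\cK$-linear map $\tau:\cK_\infty\to\cK$ of norm $1$.

Write $u=\sum u_jv_j$ and $\vartheta_i=\sum\vartheta_{ij}v_j$, with $\vartheta_{ij}\in\cK$. Fix $j$ and put $\ell=B_n/|v_j|$. By \eqref{cocycle} and \eqref{orth},
$$\Big|\gamma u_j-u_j-\sum_i\kappa_i(\gamma)\vartheta_{ij}\Big|\le\ell .$$
The $\kappa_i$ vanish on the subgroup fixing $\cK_\infty$. By Lemma \ref{ax} we may thus replace $u_j$ by an element of $\cK_\infty$, at the cost of replacing $\ell$ by $\rho^2\ell$. Applying $\tau$ now kills $\gamma u_j-u_j$ and leaves $|\sum_i\kappa_i(\gamma)\vartheta_{ij}|\le\rho^2\ell$ for all $\gamma$. Hence $|\vartheta_{ij}v_j|\le\rho^2B_n=B$ for all $i$ and $j$.
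\end{proof}

\subsection{Proof of Theorem \ref{local}}

On a chart, let $f$ be the section of $\bigwedge^n\gr^1$ with $q(e,f)=1$, and put $\mathbf e=\phi(e)=\phi_0(e)$ and $\mathbf f=\phi_0(f)$. These are sections of $\bigwedge^n\bL\otimes\ho$ over $\wt U$, and $q(\mathbf e,\mathbf f)=1$. Both are bounded, so $|\mathbf e|$ is also bounded away from $0$. The model norm of $e$ is likewise bounded above and away from $0$ on the affinoid $U$. Finitely many charts cover $Y$, and (1) follows. We turn to (2).

\medskip\noindent\emph{Step 1: We have $|\Theta(\tilde\eta)|\le\rho B$ on every integral chart.}
Choose an integral chart around $y_0$ with $s_i(y_0)=1$ for all $i$. At a lift of $y_0$ where all the roots of the $s_i$ equal $1$, the $W_i$ pull back to $0$. So $\Theta$ takes the value $\phi_{y_0}(\delta)$ there, which has norm at most $1$. Proposition \ref{higgs} and Lemma \ref{max}(1) give $|\vartheta_i(y_0)|\le B$. By Lemma \ref{change}(1), we get $|\Theta|\le B$ at every lift of $y_0$.

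By Lemma \ref{change}(2) and Proposition \ref{higgs}, the vectors $\Theta(\tilde\eta)$, for all integral charts and all lifts, lie within $\rho B$ of one another. If one of them had norm $\ell>\rho B$, then all would. Lemma \ref{max}(2) would then give a lift of $y_0$ with $|\Theta|=\ell$, a contradiction.

\medskip\noindent\emph{Step 2: Conclusion.}
Fix an integral chart and a lift $\tilde\eta$. The vector $\Theta$ acts on $\bigwedge^n\bL_\eta\otimes\cC$ by a diagonalizable operator of norm at most $\rho B$, whose eigenvalues are integers in $[-n,n]$. The eigenspaces for $-n$ and $n$ are spanned by $\mathbf e$ and $\mathbf f$. The projector onto the first can be written in two ways:
$$q(\,\cdot\,,\mathbf f)\,\mathbf e=\prod_{j=-n+1}^{n}\frac{j-\Theta}{j+n}.$$
The left side has norm $|\mathbf e||\mathbf f|$ because $q$ is unimodular. The denominators on the right are units because $p>2n$. Hence $|\mathbf e(\eta)|\,|\mathbf f(\tilde\eta)|\le(\rho B)^{2n}$ for every $\tilde\eta$.

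For $y\in(U\setminus D)(\bar k)$ we have $\beta(y)=|\mathbf e(y)|$ and $1\le|\mathbf e(y)|\,|\mathbf f(\tilde y)|$. Applying Lemma \ref{max}(1) to both $\mathbf e$ and $\mathbf f$ gives
$$(\rho B)^{-2n}\,|\mathbf e(\eta)|\le\beta(y)\le|\mathbf e(\eta)|.$$
The number $|\mathbf e(\eta)|$ is the same for all integral charts, since their generators differ by units at $\eta$. These charts contain every point of $Y(\bar k)$, because $\cY$ is proper. This proves (2).\qed

\section{Shimura Varieties}\label{S-SV}

\subsection{Basic definitions}

From now on $(G,X)$ is a Shimura datum with $G$ adjoint, $K\subset G(\A_f)$ is neat, $X^+$ is a component of $X$, and $S$ is the image of $X^+\times\{1\}$ in $S_K(G,X)$. We assume $n=\dim S>0$. We fix a $K$-stable lattice in $\fg=\Lie G$, and a smooth projective toroidal compactification $\bar S$ with strict normal crossings boundary $D$. Let $F$ be a number field containing the reflex field over which $(\bar S,D)$ is defined. Constants may depend on these data.

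Number fields are subfields of $\C$. For a place $v$ of a number field $k$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v=[k_v:\Q_v]/[k:\Q]$. A Hodge cocharacter $\mu$ acts with weight $-i$ on $V^{i,j}$.

\subsection{Automorphic vector bundles}

We consider Shimura data of three kinds: adjoint data, Siegel data, and data $(T,r)$ where $T$ is a torus which is the Mumford-Tate group of a polarizable rational Hodge structure. At neat level, a rational representation $V$ of the group gives a rational variation of Hodge structures, with underlying filtered flat bundle $V_{\dR}$. It also gives \'etale local systems $V_p$ on the canonical model, whose stalk at a point $[r,1]$ is canonically $V\otimes\Q_p$.

\begin{theorem}[Milne; Diao-Lan-Liu-Zhu]\label{real}
\begin{enumerate}
\item $V_{\dR}$ has a canonical model over the reflex field.
\item For each automorphism $\sigma$ of $\C$, the conjugate $\sigma V_{\dR}$ underlies a canonical rational variation of Hodge structures on the conjugate variety.
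\item Over each $p$-adic completion of the reflex field there is a canonical isomorphism $V_{\dR}\otimes\OB\cong V_p\otimes\OB$ respecting connections and filtrations. It extends to any smooth projective toroidal compactification with normal crossings boundary, with $V_{\dR}$ replaced by its canonical extension, which has nilpotent residues.
\end{enumerate}
These structures are functorial in $V$, and compatible with tensor products and with morphisms of Shimura data. For Siegel data they are the ones given by the homology of the universal abelian scheme.\footnote{We use this only for tensor constructions on $\End(H_1)$. There it is forced by Schur's lemma, since the monodromy acts absolutely irreducibly on $H_1$.}
\end{theorem}

For (1) and (2) see \cite[Chapter III, \S\S4--6]{Mil}, and for (3) see \cite[Theorems 3.2.12 and 5.3.1]{DLLZ2}. In particular, $\fg$ provides the data of \S\ref{S-setup} on $\bar S$ at every finite place of $F$.

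\subsection{Norms and heights}\label{S-lines}

Let $V$ be a representation of weight $0$, with a lattice stable under the level and an invariant non-degenerate symmetric form $q$. Suppose that the lowest graded piece of $V_{\dR}$ is a line bundle, in degree $-m$. Its fiber at a point over a number field $k$ has an \emph{intrinsic norm} $\|\cdot\|_v$ at each place $v$ of $k$:
\begin{itemize}
\item If $v\mid p$, it is the norm induced from $V_p\otimes\C_p$ by the Hodge-Tate isomorphism.
\item If $v\mid\infty$, choose $\sigma$ inducing $v$ and use Theorem \ref{real}(2). Identify the line with the Hodge component of type $(-m,m)$, and put $\|z\|_v=|q(z,\bar z)|^{1/2}$.
\end{itemize}
We need two cases. In each we also define a \emph{model norm} $|\cdot|_v$, which by convention equals $\|\cdot\|_v$ at infinite places.

The first case is $V_0=\bigwedge^n\fg$ on $S$, with $q$ induced by the Killing form. The line is $\lambda=\bigwedge^n\gr^{-1}\fg_{\dR}$, and we fix a projective model of $(\bar S,\lambda)$ over $\cO_F$ to define the model norms. The norm at an infinite place depends only on $\sigma|_F$. Indeed, two real structures on $\sigma\fg_{\dR}$ differ by a horizontal Lie algebra automorphism, which is trivial by Borel density. For $x\in S(k)$ put
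$$h_S(x)=\sum_vn_v\log|z|_v\qquad(0\ne z\in\lambda_x).$$

\begin{lemma}\label{weil}
For every morphism $\psi$ from $S_{\Qbar}$ to a projective space there is $C>0$ such that the Weil height of $\psi(x)$ is at most $C\,(h_S(x)+C)$ for all $x\in S(\Qbar)$.
\end{lemma}

\begin{proof}
The bundle $\omega=\lambda^{-1}=\Fil^nV_{0,\dR}$ is $\Omega^n_{\bar S}(\log D)$, and a power of it is the pullback of an ample bundle on the Baily-Borel compactification \cite[Proposition 3.4]{Mum}. So for a suitable $m$, a basis $(f_j)$ of $H^0(\bar S,\omega^m(-D))$ defines an immersion $f$ of $S$. We scale the $f_j$ to be integral on the model. At an infinite place, the norm $|q(z,\bar z)|^{1/2}$ of a local generator $z$ of $\omega$ grows at most like a power of a logarithm along $D$, because the residues are nilpotent. The $f_j$ vanish on $D$, so their norms are bounded. Evaluating them on $z^{\otimes m}$ for $z\in\lambda_x$ and summing over places shows that the height of $f(x)$ is at most $m\,h_S(x)+O(1)$. Finally, $\psi$ is given on each member of a finite open cover of $S$ by homogeneous polynomials in the $f_j$.
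\end{proof}

The second case is $\End(\bigwedge^dH_1(A,\Q))$, for an abelian variety $A/k$ of dimension $d$ with good reduction everywhere. We take the lattice given by $H_1(A,\Z)$, and $q$ is the trace form. The line is $\lambda_A=\det\Lie A\otimes\det H^1(A,\cO)$, and the abelian scheme over $\cO_k$ defines the model norms.

\begin{lemma}\label{abelian}
Let $0\ne z\in\lambda_A$. Then $\big|\log(\|z\|_v/|z|_v)\big|\le8d\log p/p$ for $v\mid p$, and
$$\sum_vn_v\log|z|_v=h_{\Fal}(A)+h_{\Fal}(A^\vee)+O_d(1).$$
\end{lemma}

\begin{proof}
The first claim is Theorem \ref{fargues} for $A$ and $A^\vee$. For the second, write $z=b\otimes b'$ at an infinite place, with $b\in\bigwedge^dH_1$ of type $(-d,0)$ and $b'\in\bigwedge^dH^1$ of type $(0,d)$. Then $\tr(z\bar z)=|b'(\bar b)|^2=|\langle b\wedge\bar b,\,b'\wedge\bar b'\rangle|$. Up to a constant depending on $d$, our norm is thus the product of the Faltings norms on $\det\Lie A$ and $\det\Lie A^\vee$.
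\end{proof}

\subsection{Special points and CM types}\label{S-special}

Let $x=[r,1]\in S$ be special. Let $T$ be the Mumford-Tate torus of $r$, let $E$ be its splitting field, and put
$$\Delta(x)=[K_T:K\cap T(\A_f)]\cdot|\disc E|.$$
The group $\Gamma=\Gal(E/\Q)$ acts faithfully on $X^*(T)$, so its order is bounded in terms of $\dim G$. Complex conjugation $c$ acts by $-1$, because $T(\R)$ is compact. Hence $E$ is a CM field. Let $2d$ be its degree.

Each CM type $\Phi\subset\Gamma=\Hom(E,\C)$ defines a Hodge structure $r_\Phi$ on $E$, namely the homology of $A_\Phi=\C^\Phi/\cO_E$. Let
$$T'\subset T\times\prod_\Phi\Res_{E/\Q}\G_m$$
be the Mumford-Tate group of $r'=(r,(r_\Phi)_\Phi)$, with Hodge cocharacter $\mu$. It is split by $E$. The datum $(T',r')$ maps to $(G,X)$. After choosing polarizations, it also maps to a Siegel datum for each $\Phi$, where we take as level the elements preserving $\widehat\cO_E$ and acting trivially modulo $12$. Let $K'\subset T'(\A_f)$ be the intersection of the preimages of these levels and of $K$. Let $k$ be the field of definition over $FE$ of the point $x'=[r',1]$ of $S_{K'}(T',r')$.

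Then $x\in S(k)$, and each $A_\Phi$ is defined over $k$ with rational $12$-torsion. So $A_\Phi$ has good reduction everywhere \cite{ST}. The Galois group of $E$ acts on $S_{K'}(T',r')$ through the reciprocity morphism $\Res_{E/\Q}\G_m\to T'$, which sends $\widehat\cO_E^\times$ into $K_{T'}\subset K_T\times\prod_\Phi\widehat\cO_E^\times$. The orbit of $x'$ therefore has at most $|\mathrm{Cl}(E)|\cdot[K_{T'}:K']$ elements. As $|\mathrm{Cl}(E)|=O(|\disc E|)$, we obtain
\begin{equation}\label{degree}
[k:\Q]=O(\Delta(x)).
\end{equation}

Put $V_\Phi=\End(\bigwedge^dH_1(A_\Phi,\Q))$. Let $\chi_0$ and $\chi_\Phi$ be the characters by which $T'$ acts on the lines $V_0^{-n,n}$ and $V_\Phi^{-d,d}$.

\begin{proposition}\label{relation}
There are integers $N>0$ and $m_\Phi$, bounded in terms of $\dim G$, such that $N\chi_0=\sum_\Phi m_\Phi\chi_\Phi$ in $X^*(T')$.
\end{proposition}

\begin{proof}
The conjugates of $\mu$ generate $T'$, so a character $\chi$ is determined by the function $f_\chi(g)=\langle\chi,g\mu\rangle$ on $\Gamma$. For any function $f$ on $\Gamma$, define $Q(f)(g)=\sum_{a\in\Gamma}f(a)f(ag)$. Call $f$ \emph{odd} if $f(cg)=-f(g)$.

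Let $\alpha$ run through the weights of $T'$ on $\fg$, with multiplicity. They are permuted by $\Gamma$, and each $f_\alpha$ is odd with values in $\{0,\pm1\}$. We have $2\chi_0=\sum_\alpha\langle\alpha,\mu\rangle\alpha$. Replacing $\alpha$ by $a^{-1}\alpha$ and summing over $a\in\Gamma$ gives
$$4d\,f_{\chi_0}=\sum_\alpha Q(f_\alpha).$$

For a CM type $\Phi$, put $\epsilon(a)=1$ if $a^{-1}\in\Phi$, and $\epsilon(a)=-1$ otherwise. This is a bijection from CM types to odd functions with values $\pm1$. Write $[a]$ for the character of the $\Phi$-th factor $\Res_{E/\Q}\G_m$ given by the embedding $a$. Then $\chi_\Phi=\sum_a\epsilon(a)[a^{-1}]$ and $f_{[a^{-1}]}(g)=(1+\epsilon(ag))/2$, so
$$2f_{\chi_\Phi}=Q(\epsilon).$$

It remains to express $Q(f)$, for odd $f$, in terms of the $Q(\epsilon)$. Choose representatives $a_1,\dots,a_d$ of $\Gamma/\langle c\rangle$. In the coordinates $y_i=f(a_i)$ we have $Q(f)=\sum_{i\le j}y_iy_jQ_{ij}$, for certain functions $Q_{ij}$ on $\Gamma$. Since $Q$ is invariant under left translation of $f$, the $Q_{ii}$ are all equal. Summing over the $2^d$ functions $\epsilon$ now gives
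$$2^dd\,Q_{ii}=\sum_\epsilon Q(\epsilon),\qquad2^dQ_{ij}=\sum_\epsilon\epsilon(a_i)\epsilon(a_j)Q(\epsilon)\quad(i<j).$$
The proposition follows, with $N=2^{d+1}d^2$.
\end{proof}

\section{Comparing Norms on Shimura Varieties}\label{S-norms}

\subsection{Intrinsic norms at special points}

We keep the notation of \S\ref{S-special}, and let the index $i$ stand for either $0$ or a CM type. Choose a vector $w_i\in V_i\otimes E$ spanning the line on which $T'$ acts by $\chi_i$. For a place $v$ of $k$, let $|w_i|_v$ be the norm defined by the lattice if $v$ is finite, and $|q(w_i,\bar w_i)|_v^{1/2}$ if $v$ is infinite.

\begin{proposition}\label{periods}
There are non-zero vectors $z_0\in\lambda_x$ and $z_\Phi\in\lambda_{A_\Phi}$, defined over $k$, such that at every place $v$ of $k$
$$N\log\frac{\|z_0\|_v}{|w_0|_v}=\sum_\Phi m_\Phi\log\frac{\|z_\Phi\|_v}{|w_\Phi|_v}.$$
Moreover, at every finite place the Hodge-Tate isomorphism at $x$ sends $\delta$ to $-d\mu\in\fg\otimes E\subset\fg\otimes\C_p$.
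\end{proposition}

\begin{proof}
By the functoriality in Theorem \ref{real} we may compute everything at $x'$. The functor $V\mapsto\gr V_{\dR,x'}$ is a fiber functor over $k$ on the representations of $T'$. As $T'$ splits over $k$, Hilbert's Theorem 90 gives an isomorphism of tensor functors $\iota:V\otimes k\to\gr V_{\dR,x'}$. Over $\C$ it differs from the isomorphism given by the Hodge decomposition by an element of $T'(\C)$, so it respects the gradings. Hence $z_i=\iota(w_i)$ lies in the required line, and $\delta=\iota(-d\mu)$.

Let $v$ be finite. Choose an embedding $\Qbar\to\C_p$ inducing it, and use it to view the $w_i$ and $\chi_i$ over $\C_p$. The composite of $\iota$ with the Hodge-Tate isomorphism is a tensor automorphism of $V\mapsto V\otimes\C_p$, and so is an element $a_v\in T'(\C_p)$. Therefore $\|z_i\|_v=|\chi_i(a_v)|\,|w_i|_v$. Also $a_v$ fixes $d\mu$, which proves the last claim.

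Let $v$ be infinite and induced by $\sigma$. Use $\sigma$ to view the $w_i$ and $\chi_i$ over $\C$, and note that it commutes with complex conjugation on the CM field $E$. The Hodge decomposition and $\iota$ identify $\sigma V_{\dR,x'}$ with $V\otimes\C$. The complex conjugation from Theorem \ref{real}(2) becomes an antilinear tensor automorphism of $V\mapsto V\otimes\C$. It is thus of the form $w\mapsto a_v\bar w$ with $a_v\in T'(\C)$. By the invariance of $q$,
$$\|z_i\|_v=|q(w_i,a_v\bar w_i)|^{1/2}=|\chi_i(a_v)|^{-1/2}\,|w_i|_v.$$

In both cases $\log(\|z_i\|_v/|w_i|_v)$ is the value at $\chi_i$ of a homomorphism $X^*(T')\to\R$ which does not depend on $i$. Now apply Proposition \ref{relation}.
\end{proof}

\subsection{Comparison of the two norms}

\begin{theorem}\label{compare}
There is a constant $C$ such that, for every finite extension $k/F$, every $x\in S(k)$, every non-zero $z\in\lambda_x$, every prime $p$ and every place $v\mid p$ of $k$,
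$$\Big|\log\frac{\|z\|_v}{|z|_v}\Big|\le C\,\frac{\log p}{p}.$$
\end{theorem}

\begin{proof}
By Theorem \ref{local}(1) we may discard finitely many primes. Fix one special point $x_0\in S$, and let $k_0$, $\mu$, $w_i$, $z_i$ be the data attached to it above. For all but finitely many finite places $v$ of $k_0$, the following hold:
\begin{itemize}
\item our model of $(\bar S,D,\lambda)$ has good reduction over $k_{0,v}$ in the sense of \S\ref{S-good}, and $x_0$ does not reduce into the boundary;
\item $p>2n$, and at $p$ the lattice in $\fg$ is closed under the bracket and unimodular for $q$;
\item $|d\mu|_v\le1$, and $|w_i|_v=|z_i|_v=1$ for all $i$.
\end{itemize}
At such a place, Proposition \ref{periods} and Lemma \ref{abelian} give
$$N\log\beta(x_0)=N\log\|z_0\|_v=\sum_\Phi m_\Phi\log\|z_\Phi\|_v=O(\log p/p).$$
By the last claim of Proposition \ref{periods}, Theorem \ref{local}(2) applies with $y_0=x_0$. Hence $\log\beta=O(\log p/p)$ on all of $S(\overline{k_{0,v}})$. This covers every case, since each place of $k$ extends to $kk_0$.
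\end{proof}

\section{Heights of Special Points}\label{S-heights}

\subsection{Main height bound}

We need the following estimate for the preimages of special points in $X$.

\begin{theorem}[Daw-Orr {\cite[Theorem 1.4]{DO}}]\label{daworr}
Every special point $x\in S$ can be written as $[r,1]$ in such a way that the image of $r$ in the compact dual $\check X(\Qbar)$ has logarithmic height $O(\log\Delta(x))$.
\end{theorem}

\begin{theorem}\label{main}
Let $x\in S$ be special. With the notation of \S\ref{S-special},
$$h_S(x)\le\frac1N\sum_\Phi m_\Phi\big(h_{\Fal}(A_\Phi)+h_{\Fal}(A_\Phi^\vee)\big)+O(\log\Delta(x)).$$
\end{theorem}

\begin{proof}
Choose $r$ as in Theorem \ref{daworr}. With the vectors of Proposition \ref{periods}, but using model norms, put
$$\epsilon_v=N\log\frac{|z_0|_v}{|w_0|_v}-\sum_\Phi m_\Phi\log\frac{|z_\Phi|_v}{|w_\Phi|_v},\qquad b_i=\sum_vn_v\log|w_i|_v .$$
By the product formula, $b_i$ does not depend on the scaling of $w_i$. Summing over $v$ and using Lemma \ref{abelian}, we find
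$$Nh_S(x)=\sum_\Phi m_\Phi\big(h_{\Fal}(A_\Phi)+h_{\Fal}(A_\Phi^\vee)\big)+\sum_vn_v\epsilon_v+Nb_0-\sum_\Phi m_\Phi b_\Phi+O(1).$$
We bound the three error terms in turn.

\medskip\noindent\emph{Step 1: The local errors.}
By Proposition \ref{periods}, $\epsilon_v$ would vanish if we used intrinsic norms. So $\epsilon_v=0$ for $v\mid\infty$. For $v\mid p$, Theorem \ref{compare} and Lemma \ref{abelian} give $|\epsilon_v|\le C\log p/p$, with $C$ independent of $x$.

On the other hand, every norm occurring in $\epsilon_v$ is the norm of a $k$-rational vector with respect to an $\cO_{k_v}$-lattice. Hence $\epsilon_v$ is an integer multiple of $(\log p)/e_v$, where $e_v\le[k:\Q]$ is the ramification index. It follows that $\epsilon_v=0$ whenever $p>C[k:\Q]$. By Mertens' estimate and \eqref{degree},
$$\sum_vn_v|\epsilon_v|\le\sum_{p\le C[k:\Q]}C\,\frac{\log p}p=O(\log\Delta(x)).$$

\noindent\emph{Step 2: The term $b_0$.}
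Take coordinates in a basis of the lattice in $V_0$. At a finite place $|w_0|_v$ is the largest absolute value of a coordinate, and at an infinite place it is at most a constant times this. So $b_0$ is at most the height of $[w_0]\in\bP(V_0)(\Qbar)$, plus $O(1)$. The conjugate point $[\bar w_0]$ is the line $\bigwedge^n\Fil^1\fg_\C$, which is the image of $r$ under the Pl\"ucker embedding of $\check X$. Theorem \ref{daworr} gives $b_0\le O(\log\Delta(x))$.

\medskip\noindent\emph{Step 3: The terms $b_\Phi$.}
Let $(e_a)_{a\in\Gamma}$ be the basis of idempotents of $H_1(A_\Phi,\Q)\otimes E=E\otimes E$, with dual basis $(e_a^*)$. Both $e_a^*$ and $(\disc E)\,e_a$ are integral for the lattice $\cO_E$. We may take
$$w_\Phi=\bigwedge_{a\in\Phi}e_a\otimes\bigwedge_{a\in\Phi}e^*_{ca}.$$
Then $q(w_\Phi,\bar w_\Phi)=1$, so the infinite places contribute nothing to $b_\Phi$. At a finite place, $|w_\Phi|_v$ and $|\bar w_\Phi|_v$ are at most $|\disc E|_v^{-d}$, and their product is at least $1$. Therefore $|b_\Phi|\le d\log|\disc E|$.
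\end{proof}

The Faltings heights are controlled by the following consequence of the averaged Colmez formula.

\begin{theorem}[Tsimerman {\cite[Corollary 3.3]{Tsi}}]\label{colmez}
Let $E$ be a CM field of degree $2d$, and let $A$ be an abelian variety of dimension $d$ with complex multiplication by $\cO_E$. Then $|h_{\Fal}(A)|=O_{d,\varepsilon}(|\disc E|^\varepsilon)$ for every $\varepsilon>0$.
\end{theorem}

The proof given there covers all CM types, primitive or not. It bounds the sum of the heights over all types using \cite{AGHM,YZ}, and bounds each height from below by a constant using a theorem of Bost.

\begin{proof}[Proof of Theorem \ref{height}]
Both $A_\Phi$ and $A_\Phi^\vee$ have complex multiplication by $\cO_E$. So Lemma \ref{weil} and Theorems \ref{main} and \ref{colmez} give $h(x)=O_\varepsilon(\Delta(x)^\varepsilon)$ for the special points of $S$.

It remains to reduce to this situation. There is nothing to prove in dimension $0$. Passing to a neat subgroup of $K$ changes $M$ by a bounded factor, and Lemma \ref{weil} applies to the pullback of $h$. So we may assume that $K$ is neat. Choose finitely many $g_j\in G(\A_f)$ such that the sets $X^+\times\{g_j\}$ cover $S_K(G,X)$. Given $x=[r,a]$ with $a\in T(\A_f)$, choose $\gamma\in G(\Q)$ and $j$ with $\gamma r\in X^+$ and $\gamma a\in g_jK$. Translation by $g_j^{-1}$ carries $x$ to the point $[\gamma r,1]$ at level $g_jKg_j^{-1}=\gamma aKa^{-1}\gamma^{-1}$. Since $a$ commutes with $T$, the torus $\gamma T\gamma^{-1}$ has the same index $M$ at this level. The Mumford-Tate group of $\gamma r$ is a subtorus of it, so $\Delta([\gamma r,1])\le M\,|\disc E_T|$. Only finitely many levels occur, and the theorem follows.
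\end{proof}

\subsection{From the height bound to Andr\'e-Oort}

\begin{theorem}[Binyamini-Schmidt-Yafaev {\cite[Theorem 2]{BSY}}]\label{bsy}
Let $S$ be as in \S\ref{S-SV}, with a Weil height $h$. Suppose that for every $\varepsilon>0$ the special points of $S$ satisfy $h(x)=O_\varepsilon(\Delta(x)^\varepsilon)$. Then the Andr\'e-Oort conjecture holds for $S$, and for every mixed Shimura variety whose pure part is $S$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{ao}]
The statement is unaffected by passing to the adjoint datum, changing the level, or applying a Hecke translation \cite[\S2]{EY}. We may therefore assume that the Shimura variety is $S$. Theorem \ref{height} is then exactly the hypothesis of Theorem \ref{bsy}.
\end{proof}

\begin{thebibliography}{DLLZ2}

\bibitem[And]{And} Y. Andr\'e, \textbf{Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire}, \emph{J. Reine Angew. Math.} 505 (1998), 203--208.

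\bibitem[AGHM]{AGHM} F. Andreatta, E. Goren, B. Howard and K. Madapusi Pera, \textbf{Faltings heights of abelian varieties with complex multiplication}, \emph{Ann. of Math.} 187 (2018), 391--531.

\bibitem[Ax]{Ax} J. Ax, \textbf{Zeros of polynomials over local fields: the Galois action}, \emph{J. Algebra} 15 (1970), 417--428.

\bibitem[BSY]{BSY} G. Binyamini, H. Schmidt and A. Yafaev, \textbf{Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach}, \emph{Math. Ann.} 385 (2023), 961--973.

\bibitem[Col]{Col} P. Colmez, \textbf{P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe}, \emph{Ann. of Math.} 138 (1993), 625--683.

\bibitem[DO]{DO} C. Daw and M. Orr, \textbf{Heights of pre-special points of Shimura varieties}, \emph{Math. Ann.} 365 (2016), 1305--1357; corrected version arXiv:1502.00822.

\bibitem[DLLZ1]{DLLZ1} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \textbf{Logarithmic adic spaces: some foundational results}, in \emph{$p$-adic Hodge theory, singular varieties, and non-abelian aspects}, Simons Symposia, Springer, 2023.

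\bibitem[DLLZ2]{DLLZ2} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \textbf{Logarithmic Riemann-Hilbert correspondences for rigid varieties}, \emph{J. Amer. Math. Soc.} 36 (2023), 483--562.

\bibitem[EY]{EY} B. Edixhoven and A. Yafaev, \textbf{Subvarieties of Shimura varieties}, \emph{Ann. of Math.} 157 (2003), 621--645.

\bibitem[Fal]{Fal} G. Faltings, \textbf{$p$-adic Hodge theory}, \emph{J. Amer. Math. Soc.} 1 (1988), 255--299.

\bibitem[FGL]{FGL} L. Fargues, A. Genestier and V. Lafforgue, \textbf{L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld}, Progr. Math. 262, Birkh\"auser, 2008.

\bibitem[GZ]{GZ} Z. Guo and R. Zhao, \textbf{Adelic line bundles and heights of CM tori}, arXiv:2612.14335.

\bibitem[KY]{KY} B. Klingler and A. Yafaev, \textbf{The Andr\'e-Oort conjecture}, \emph{Ann. of Math.} 180 (2014), 867--925.

\bibitem[Mil]{Mil} J. Milne, \textbf{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in \emph{Automorphic forms, Shimura varieties, and $L$-functions I}, Academic Press, 1990, 283--414.

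\bibitem[Mum]{Mum} D. Mumford, \textbf{Hirzebruch's proportionality theorem in the non-compact case}, \emph{Invent. Math.} 42 (1977), 239--272.

\bibitem[Pan]{Pan} L. Pan, \textbf{On locally analytic vectors of the completed cohomology of modular curves}, \emph{Forum Math. Pi} 10 (2022).

\bibitem[Pil]{Pil} J. Pila, \textbf{O-minimality and the Andr\'e-Oort conjecture for $\C^n$}, \emph{Ann. of Math.} 173 (2011), 1779--1840.

\bibitem[PST]{PST} J. Pila, A. Shankar and J. Tsimerman, with an appendix by H. Esnault and M. Groechenig, \textbf{Canonical heights on Shimura varieties and the Andr\'e-Oort conjecture}, arXiv:2109.08788.

\bibitem[PZ]{PZ} J. Pila and U. Zannier, \textbf{Rational points in periodic analytic sets and the Manin-Mumford conjecture}, \emph{Rend. Lincei Mat. Appl.} 19 (2008), 149--162.

\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \textbf{Locally analytic completed cohomology}, arXiv:2209.01057.

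\bibitem[Sch1]{Sch1} P. Scholze, \textbf{Perfectoid spaces: a survey}, in \emph{Current developments in mathematics 2012}, Int. Press, 2013, 193--227.

\bibitem[Sch2]{Sch2} P. Scholze, \textbf{On torsion in the cohomology of locally symmetric varieties}, \emph{Ann. of Math.} 182 (2015), 945--1066.

\bibitem[ST]{ST} J.-P. Serre and J. Tate, \textbf{Good reduction of abelian varieties}, \emph{Ann. of Math.} 88 (1968), 492--517.

\bibitem[Shi]{Shi} K. Shimizu, \textbf{Constancy of generalized Hodge-Tate weights of a local system}, \emph{Compos. Math.} 154 (2018), 2606--2642.

\bibitem[Tat]{Tat} J. Tate, \textbf{$p$-divisible groups}, in \emph{Proc. Conf. Local Fields (Driebergen, 1966)}, Springer, 1967, 158--183.

\bibitem[Tsi]{Tsi} J. Tsimerman, \textbf{The Andr\'e-Oort conjecture for $\cA_g$}, \emph{Ann. of Math.} 187 (2018), 379--390.

\bibitem[UY]{UY} E. Ullmo and A. Yafaev, \textbf{Galois orbits and equidistribution of special subvarieties: towards the Andr\'e-Oort conjecture}, \emph{Ann. of Math.} 180 (2014), 823--865.

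\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \textbf{On the averaged Colmez conjecture}, \emph{Ann. of Math.} 187 (2018), 533--638.

\bibitem[Zha]{Zha} R. Zhao, \textbf{Heights of special points on quaternionic Shimura varieties}, arXiv:2309.08886.

\end{thebibliography}

\end{document}
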